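\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,fullpage}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textup{(\arabic*)}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{hyp}{Hypothesis $\mathrm{Z}(\delta)$}
\newtheorem*{rmks}{Remarks}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\Mf}{\mathfrak{M}}
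\newcommand{\N}{\mathrm{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}

\title{A Bach bound for the tame kernel of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bass and Tate proved that the tame kernel of a number field lies in the group generated by the Steinberg symbols of $S$-units once $S$ is large. The known explicit versions require all primes up to a power of the discriminant. Assuming the generalized Riemann hypothesis, or only a zero-free half-plane for Hecke $L$-functions, we show that the primes up to a power of the logarithm of the discriminant suffice, uniformly in the degree. The proof rests on a quasirandomness property of the solutions of a unit equation.
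\end{abstract}

\maketitle

\section{Introduction and statement of results}

In what follows, $F$ is a number field of degree $n$ with ring of integers $\Oc$, and $\Delta$ is the absolute value of its discriminant. For a finite set $S$ of prime ideals, $\Oc_S$ is the ring of $S$-integers and $U_S\coloneqq\Oc_S^\times$. We write $S(B)$ for the set of primes of norm at most $B$. By Matsumoto's theorem, $K_2(F)$ is generated by bimultiplicative symbols $\{a,b\}$, $a,b\in F^\times$, subject to $\{x,1-x\}=1$. The tame symbols $\partial_\pf$ give an exact sequence (see \cite[Theorem V.6.8]{Wei})
\begin{equation}\label{eq:loc}
 0\longrightarrow K_2(\Oc_S)\longrightarrow K_2(F)\longrightarrow\bigoplus_{\pf\notin S}(\Oc/\pf)^\times\longrightarrow0 .
\end{equation}
The group $K_2(\Oc)$ is called the \emph{tame kernel}. It is finite by a theorem of Garland \cite{Gar}, and it plays the role of a class group for $\zeta_F$ at $s=-1$.

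Let $\{U_S,U_S\}\subseteq K_2(\Oc_S)$ be the subgroup generated by the symbols of $S$-units. In 1973, Bass and Tate \cite{BT} proved that
\begin{equation}\label{eq:BT}
 K_2\big(\Oc_{S(B)}\big)=\big\{U_{S(B)},U_{S(B)}\big\}
\end{equation}
if $B$ is large in terms of $F$. In particular, the right-hand side then contains the tame kernel, and this is the standard way to produce generators of $K_2(\Oc)$. Browkin \cite{Bro} made this containment explicit for imaginary quadratic fields. Groenewegen \cite{Gro} improved Browkin's bound and showed that $B\ge4\Delta^{3/2}$ suffices for every $F$. Belabas and Gangl \cite{BG} computed many tame kernels by lowering this bound on a computer, one prime at a time.

For the class group, the corresponding statement is Minkowski's bound $\Delta^{1/2}$. Bach \cite{Bach} replaced it by $12\log^2\Delta$ under the generalized Riemann hypothesis (GRH). This raises the question whether the tame kernel has a Bach bound too. Bach's argument does not carry over, since the class field attached to a character of $K_2(\Oc)$ of prime order $\ell$ lies above $F(\mu_\ell)$, and $\ell$ may be large. To our knowledge, no bound below a power of $\Delta$ has been published, even for quadratic fields and under GRH. In this paper, we answer the question affirmatively. We require the following hypothesis, where $0<\delta\le\frac12$; the case $\delta=\frac12$ is GRH.

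\begin{hyp}
For every unitary Hecke character $\psi$ of $F$, of finite or infinite order, we have $L(s,\psi)\ne0$ for $\re(s)>1-\delta$.
\end{hyp}

\begin{thm}\label{thm:main}
Let $\kappa\coloneqq\frac{9}{2\delta}$. There is a constant $C$, depending only on $\delta$, such that \eqref{eq:BT} holds whenever $F$ satisfies $\mathrm{Z}(\delta)$ and
\[
 B\ge C\left(n^6+\log\Delta\right)^{\kappa}.
\]
\end{thm}

Minkowski's bound gives $n\ll\log\Delta$ for $F\ne\Q$. Hence, under GRH, the primes of norm $O(\log^9\Delta)$ suffice in any fixed degree, and the primes of norm $O(\log^{54}\Delta)$ suffice for all $F\neq\Q$.

\begin{rmks}\
\begin{enumerate}
\item A power of $\log\Delta$ is necessary in Theorem \ref{thm:main}. For $B\ge9$, the Chinese remainder theorem yields an imaginary quadratic field with $\log\Delta\ll B$ in which all primes $p\le B$ are inert. Then $U_{S(B)}\subset\Q^\times$, so $\partial_{3\Oc}$ maps the right-hand side of \eqref{eq:BT} into $\mathbb F_3^\times$. By \eqref{eq:loc}, it maps the left-hand side onto $\mathbb F_9^\times$.
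\item Zero-free half-planes for Hecke characters of \emph{finite} order were recently obtained, see \cite{OAI}, \cite{Liu}, and the work of Cureton and Thorner discussed in \cite{Liu}. Our proof also uses characters of infinite order, so these results do not make Theorem \ref{thm:main} unconditional.
\item Like Bach's theorem, Theorem \ref{thm:main} concerns generators. We make no claim about relations.
\end{enumerate}
\end{rmks}

To state two consequences, let $\St_N(\Oc_S)$ be the Steinberg group, and let $h_{12}(u)$, $u\in U_S$, be the usual lift of $\operatorname{diag}(u,u^{-1},1,\dots,1)$ to it (see \cite[\S9]{Mil}).

\begin{cor}\label{cor:main}
Suppose that $F\ne\Q$ and $B$ satisfy the assumptions of Theorem \ref{thm:main}, and let $S=S(B)$.
\begin{enumerate}
\item The tame kernel can be generated by $O_\delta((\log\Delta)^{12\kappa+2})$ elements.
\item For $N\ge4$, Steinberg's presentation of $\SL_N$ over a field is valid over $\Oc_S$. That is, $\SL_N(\Oc_S)$ is the quotient of $\St_N(\Oc_S)$ by the relations $h_{12}(u)h_{12}(u')=h_{12}(uu')$.
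\end{enumerate}
\end{cor}

The method of Bass and Tate reduces Theorem \ref{thm:main} to the following result on unit equations.

\begin{thm}\label{thm:unit}
Assume $\mathrm{Z}(\delta)$, and let $\pf$ be a prime with $\N\pf>C(n^6+\log\Delta)^\kappa$. Let $S$ consist of all primes of norm less than $\N\pf$, together with any set of primes of norm $\N\pf$ other than $\pf$. Then there exists $\pi\in U_{S\cup\{\pf\}}$ with $\ord_\pf(\pi)=1$, and the kernel of $U_S\to(\Oc/\pf)^\times$ is generated by
\[
 \{x\in U_S\colon 1-x\in\pi U_S\}.
\]
\end{thm}

To prove Theorem \ref{thm:unit}, we fix an element $a$ of the kernel and join two $S$-units $u,u'$ if $u-au'\in\pi U_S$. We show that a weighted piece of this graph is quasirandom. A character $\chi$ of $U_S$ which is trivial on the above set satisfies $\chi(u/u')=\chi(a)$ along every edge, and quasirandomness then forces $\chi(a)=1$.

Several known ideas enter here. Lagarias and Soundararajan \cite{LS} counted smooth solutions of $A+B=C$ over $\Q$ under GRH by expanding additive characters into multiplicative ones, and we treat the major arcs in the same way. Our bilinear estimate on the minor arcs and our duality argument are modelled on work of Harper \cite{Har} and Bourgain \cite{Bou}, and we remove small primes as in Green's $W$-trick \cite{Gre}. Random products of small primes in Arakelov ray class groups are studied in \cite{BDPW,BPW}, and Section \ref{sec:equi} is a variant of that method.

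Section \ref{sec:prelim} fixes notation and collects estimates for Hecke characters. In Section \ref{sec:equi} we show that products of small primes equidistribute in the idele class group, and obtain generators of small height. Section \ref{sec:mu} studies exponential sums over $S$-units. In Section \ref{sec:proofs} we count solutions of the unit equation and deduce the results stated above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ideles and Hecke characters}

At an infinite place $v$, we let $|\cdot|_v$ be the usual absolute value, and at a prime $\lf$ we put $|x|_\lf\coloneqq\N\lf^{-\ord_\lf(x)}$. Set $\nm{\cdot}_v\coloneqq|\cdot|_v^2$ if $v$ is complex and $\nm{\cdot}_v\coloneqq|\cdot|_v$ otherwise. The norm and the height of an idele $g\in\A^\times$ are
\[
 \nm g\coloneqq\prod_v\nm{g_v}_v,\qquad \hgt(g)\coloneqq\sum_v\big|\log\nm{g_v}_v\big| .
\]
We fix uniformizers $\varpi_\lf\in\A^\times$ and define $\varpi_\af$ multiplicatively. For an ideal $\mf\subseteq\Oc$, let $K(\mf)$ be the group of elements of $\wh\Oc^\times$ congruent to $1$ modulo $\mf$. Using real and imaginary parts, we identify $F_\infty$ with $\R^n$. The coordinates give invariant derivations $D_1,\dots,D_n$ of $F_\infty^\times$. For a Hecke character $\psi$, always assumed unitary, we define $t_m(\psi)\in\R$ by $D_m\psi=it_m(\psi)\psi$.

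We use the Haar measure on $\A^\times$ which gives $\wh\Oc^\times$ volume $1$ and is $dx/\nm x_v$ at $v\mid\infty$. Let $d\psi$ be the dual measure on the character group of $\A^\times/F^\times$. On the line $\psi=\nm\cdot^{it}$ it equals $c_F\,dt$, where $(2\pi c_F)^{-1}$ is the volume of the norm one idele class group. This volume is at most $e^{O(n)}$ times the product of the class number and the regulator. That product is at most $\sqrt\Delta\,(n+\log\Delta)^n$ by \cite[Theorem 6.5]{Len}, and thus
\begin{equation}\label{eq:cF}
 c_F^{-1}\le e^{O(n)}\sqrt\Delta\,(n+\log\Delta)^n .
\end{equation}
For a function $\phi$ on $\A^\times$, put $\wt\phi(\psi)\coloneqq\int\phi\psi$. Moreover, let
\[
 \Omega\coloneqq\wh\Oc^\times\times\big\{g\in F_\infty^\times\colon|g_v-1|_v\le\tfrac14\text{ for all }v\mid\infty\big\}.
\]

\begin{lemma}\label{lem:planch}\
\begin{enumerate}
\item If $\phi\in L^2(\A^\times)$ is supported in a translate of $\Omega$, then $\int|\wt\phi(\psi)|^2d\psi=\int|\phi|^2$.
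\item For $M_1,\dots,M_n\ge1$, the characters $\psi$ that are trivial on $K(\mf)$ and satisfy $|t_m(\psi)|\le M_m$ for all $m$ form a set of measure at most $4(4n)^n\N\mf\,M_1\cdots M_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $x\in F^\times\cap\Omega\Omega^{-1}$, then $x-1\in\Oc$ and $|x-1|_v\le\frac23$ for all $v\mid\infty$, so $x=1$. Hence translates of $\Omega$ inject into $\A^\times/F^\times$, and the claim is Plancherel's theorem.

(2) Let $\phi$ be the indicator function of $K(\mf)\times\exp(\prod_m[-\frac1{8nM_m},\frac1{8nM_m}])\subseteq\Omega$. We have $\int\phi\ge\N\mf^{-1}\prod_m(4nM_m)^{-1}$, and $|\wt\phi(\psi)|\ge\frac12\int\phi$ for the characters in question. Now apply (1).
\end{proof}

\subsection{Sums over small primes}

Until the proof of Theorem \ref{thm:unit} is complete, we assume $\mathrm Z(\delta)$ and fix $\pf$ and $S$ as in that theorem. We set
\[
 y\coloneqq\tfrac13\N\pf,\quad L\coloneqq y^{1/\kappa},\quad k\coloneqq\lceil L\log L\rceil,\quad X\coloneqq y^k,\quad Y\coloneqq L^k,\quad \tau\coloneqq L^{-7/2}\log^3L .
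\]
By choosing $C$ large, we may suppose that $L\ge n^6+\log\Delta$ and that $L$ is large in terms of $\delta$. Implied constants depend only on $\delta$, and $o(1)$ refers to $L\to\infty$, uniformly in $F$. We repeatedly use that
\[
 X=Y^\kappa\ge Y^9,\qquad y^{\delta}=L^{9/2},\qquad \max\big(\Delta,\,n^n,\,y^n,\,c_F^{-1}\big)\le e^{O(L)},\qquad e^{O(L\log L)}=Y^{o(1)},
\]
where the bound for $c_F^{-1}$ comes from \eqref{eq:cF}.

Fix a smooth even probability density $\omega$ supported in $[-1,1]$, and let $\wh\omega(t)\coloneqq\int\omega(x)e^{-itx}dx$. Define
\[
 p(\lf)\coloneqq\frac{\log\N\lf}{\N\lf}\,\omega\Big(\log\frac{\N\lf}{y}\Big),\qquad r_j(\af)\coloneqq\sum_{\lf_1\cdots\lf_j=\af}p(\lf_1)\cdots p(\lf_j),\qquad \rho_\mf(\psi)\coloneqq\sum_{\lf\nmid\mf}p(\lf)\psi(\varpi_\lf),
\]
where the second sum is over ordered tuples of primes and $\psi$ is trivial on $K(\mf)$. We abbreviate $\rho_\mf(t)\coloneqq\rho_\mf(\nm\cdot^{it})$. Since $ey<\N\pf$, every prime with $p(\lf)\ne0$ lies in $S$. The next lemma is the only place where $\mathrm Z(\delta)$ is used.

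\begin{lemma}\label{lem:primes}
Let $\N\mf\le X$ and $\prod_m(1+|t_m(\psi)|)\le X^2$. If $\psi=\nm\cdot^{it}$, then $|\rho_\mf(t)-y^{-it}\wh\omega(t)|\le\frac\tau2$. If $\psi$ is not of this form, then $|\rho_\mf(\psi)|\le\frac\tau2$.
\end{lemma}

\begin{proof}
Higher prime powers and the primes dividing $\mf$ contribute $O(ny^{-1/2}+y^{-1}\log X)$ to the corresponding von Mangoldt sum. Up to this error, $\rho_\mf(\psi)$ therefore equals
\[
 -\frac1{2\pi i}\int_{(2)}\frac{L'}{L}(s,\psi)\,y^{s-1}\left(\int\omega(x)e^{(s-1)x}dx\right)ds .
\]
The inner integral decays rapidly in vertical strips. By $\mathrm Z(\delta)$ and the functional equation, the non-trivial zeros satisfy $\delta\le\re(s)\le1-\delta$. By \cite[Proposition 5.7]{IK}, both the number of these zeros with ordinate in $[u,u+1]$ and the size of $\frac{L'}{L}(\frac\delta2+iu,\psi)$ are $O(\log X+n\log(3+|u|))$. We move the contour to $\re(s)=\frac\delta2$. There is a pole at $s=1-it$ exactly if $\psi=\nm\cdot^{it}$, and it contributes $y^{-it}\wh\omega(t)$. Everything else is $O(y^{-\delta}\log X)=O(\tau/\log L)$.
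\end{proof}

Note that $k\tau\to0$. Lemma \ref{lem:primes} and the bound $r_j\le j!\,(\max p)^j$ give
\begin{equation}\label{eq:r}
 \sum_\af r_j(\af)\ll1,\qquad \max_\af r_j(\af)\le\big(L^{1+o(1)}/y\big)^j\qquad(0\le j\le2k).
\end{equation}

\begin{lemma}\label{lem:laplace}
There is a constant $c_\omega>0$ such that, for $L\le j\le2k$, $\N\mf\le X$, and $1\le A\le y$,
\[
 \sqrt j\int_{-y}^y\Big(|\wh\omega(t)|+\frac1k\Big)^jdt\ll1,\qquad \sqrt j\int_{-y}^y\big(Ay^j\big)^{it}\rho_\mf(t)^j\,dt=c_\omega+o(1).
\]
\end{lemma}

\begin{proof}
For some $c>0$, we have $|\wh\omega(t)|\le e^{-ct^2}$ if $|t|\le1$ and $|\wh\omega(t)|\le1-c$ if $|t|\ge1$. By Lemma \ref{lem:primes}, both integrands are thus $O(e^{-cjt^2})$ for $|t|\le1$, and the range $|t|\ge1$ contributes $o(1)$. This gives the first claim. After substituting $t=s/\sqrt j$, the second integrand tends to $\exp(-\frac{s^2}2\int x^2\omega(x)dx)$, because $j\tau\to0$ and $\log y=o(\sqrt j)$. Dominated convergence gives the second claim.
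\end{proof}

\section{Equidistribution of products of small primes}\label{sec:equi}

\subsection{The main estimate}

We first count generators of products of small primes against a smooth weight.

\begin{prop}\label{prop:equi}
Let $M_1,\dots,M_n\ge1$, and suppose that $\Cc\coloneqq\N\mf\,M_1\cdots M_n\le X$. Let $\phi$ be a smooth $K(\mf)$-invariant function supported in a translate of $\Omega$, with
\[
 \big|D_1^{\epsilon_1}\cdots D_n^{\epsilon_n}\phi\big|\le e^{O(n)}M_1^{\epsilon_1}\cdots M_n^{\epsilon_n}\qquad\big(\epsilon\in\{0,2\}^n\big).
\]
Then we have, for $0\le j\le2k$,
\[
 \sum_{(\af,\mf)=1}r_j(\af)\sum_{x\in F^\times}\phi\big(x\varpi_\af^{-1}\big)=c_F\int_{-y}^y\wt\phi\big(\nm\cdot^{it}\big)\rho_\mf(t)^j\,dt+O\big(e^{O(L)}\Cc^{1/2}\tau^j\big).
\]
\end{prop}

\begin{proof}
Only characters trivial on $K(\mf)$ occur. Put $M(\psi)\coloneqq\prod_m(1+|t_m(\psi)|/M_m)$. Lemma \ref{lem:planch} (1), applied to the derivatives of $\phi$, shows that $\int|\wt\phi(\psi)|^2M(\psi)^4d\psi\le e^{O(n)}$. Lemma \ref{lem:planch} (2) and a dyadic decomposition of each $t_m$ show that $\int M(\psi)^{-2}d\psi\le e^{O(L)}\Cc$. By the Cauchy--Schwarz inequality,
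\begin{equation}\label{eq:L1}
 \int\big|\wt\phi(\psi)\big|M(\psi)\,d\psi\le e^{O(L)}\Cc^{1/2}.
\end{equation}
Hence Fourier inversion on $\A^\times/F^\times$ applies, and the sum in question equals $\int\wt\phi(\psi)\rho_\mf(\psi)^jd\psi$.

The characters $\nm\cdot^{it}$ with $|t|\le y$ yield the main term. Let $\psi$ be any other character. If $M(\psi)\le X$, then $|\rho_\mf(\psi)|\le\tau$ by Lemma \ref{lem:primes} and the bound $\wh\omega(t)\ll|t|^{-1}$. If $M(\psi)>X$, then $|\rho_\mf(\psi)|^j\ll1\le M(\psi)\tau^j$, by \eqref{eq:r} and since $\tau^{2k}\ge X^{-1}$. In both cases $|\rho_\mf(\psi)|^j\ll M(\psi)\tau^j$, and \eqref{eq:L1} gives the error term.
\end{proof}

\subsection{Generators of small height}

Fix a smooth even function $\vartheta$ on $\R$, supported in $[-\frac12,\frac12]$, with $0\le\vartheta\le1=\vartheta(0)$ and with non-negative Fourier transform. Put $\Theta_\infty(x)\coloneqq\prod_m\vartheta(x_m)$ for $x\in F_\infty$. Let $\Jc$ be the group of ideles of norm $1$ which are units at all primes outside $S$ and are congruent to $1$ modulo $\pf$ at $\pf$. Then $U_1\coloneqq F^\times\cap\Jc$ is the kernel of $U_S\to(\Oc/\pf)^\times$.

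\begin{lemma}\label{lem:approx}
For every idele $g$ of norm $1$, there exists $x\in F^\times$ such that
\[
 x/g\in\Jc,\qquad (x/g)_\pf\equiv1\pmod{\pf^2},\qquad \hgt(x/g)\ll L\log L .
\]
\end{lemma}

\begin{proof}
Let $j\coloneqq\lceil L\rceil$, and let $\lambda_0\in F_\infty^\times$ have all components equal to $y^{j/n}$. Let $\phi_0$ be the product of the indicator function of $K(\pf^2)$ with the function $\Theta_\infty(y^2(x-1))$ on $F_\infty^\times$. We apply Proposition \ref{prop:equi} to $\phi(g')\coloneqq\phi_0(g'/(g\lambda_0))$, with $\mf=\pf^2$ and $M_m=y^2$. For $|t|\le y$ we have
\[
 \wt\phi\big(\nm\cdot^{it}\big)=y^{ijt}\big(1+O(n/y)\big)\int\phi_0 .
\]
By Lemma \ref{lem:laplace}, the main term is $(c_\omega+o(1))c_Fj^{-1/2}\int\phi_0$, which has size at least $e^{-O(L)}$. The error term $e^{O(L)}\tau^j$ is smaller. Hence $x/g\in\varpi_\af\lambda_0\operatorname{supp}(\phi_0)$ for some $x\in F^\times$ and some product $\af$ of $j$ primes of $S$. This $x$ has the required properties.
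\end{proof}

\begin{prop}\label{prop:gens}\
\begin{enumerate}
\item There exists $\pi\in U_{S\cup\{\pf\}}$ with $\ord_\pf(\pi)=1$.
\item The group $U_1$ is generated by elements $a$ with $\ord_\pf(1-a)=1$ and $\hgt(a)\ll L\log L$.
\end{enumerate}
\end{prop}

\begin{proof}
For an idele $g$, let $g^\circ$ be obtained by dividing each infinite component by $\nm g^{1/n}$. The map $g\mapsto g^\circ$ is a homomorphism which fixes the ideles of norm $1$, and $\hgt(g^\circ)\le2\hgt(g)$.

(1) Apply Lemma \ref{lem:approx} to $\varpi_\pf^\circ$.

(2) The group $\Jc$ is generated by $K(\pf)$, the $\varpi_\lf^\circ$ with $\lf\in S$, and the $g^\circ$ with $g\in F_\infty^\times$ and $\hgt(g)\le1$. Given $u\in U_1$, we can therefore find $1=g_0,g_1,\dots,g_N=u$ in $\Jc$ with $\hgt(g_m/g_{m-1})\ll\log L$. Put $x_0\coloneqq1$ and $x_N\coloneqq u$, and for $0<m<N$ let $x_m$ be obtained from $g_m$ by Lemma \ref{lem:approx}. The quotients $x_m/x_{m-1}$ lie in $U_1$, have height $O(L\log L)$, and have product $u$.

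Applying Lemma \ref{lem:approx} to an element of $K(\pf)\setminus K(\pf^2)$, we obtain $a_0\in U_1$ of height $O(L\log L)$ with $\ord_\pf(1-a_0)=1$. We add $a_0$ to the generators, and replace each generator $a\equiv1\pmod{\pf^2}$ by $aa_0$.
\end{proof}

\section{The measures $\mu$ and their Fourier transforms}\label{sec:mu}

\subsection{Boxes}

Put $z\coloneqq L^{5/6}$, so that $z\ge n^5$ and $nz\le L$. Let $\tf$ be a squarefree ideal which is divisible by all primes of norm at most $z$ and satisfies $\log\N\tf\ll L\log L$. Let $T$ consist of the infinite places and the primes dividing $\tf$. On $F_T\coloneqq\prod_{v\in T}F_v$ we write
\[
 \nm x_T\coloneqq\prod_{v\in T}\nm{x_v}_v,\qquad \br x\coloneqq\prod_{v\in T}\max\big(1,\nm{x_v}_v\big),\qquad \ee(x)\coloneqq\prod_{v\in T}\ee_v(x_v),
\]
where $\prod_v\ee_v$ is the standard character of $\A/F$.

The ring $\Oc_T$ of elements integral outside $T$ is a lattice in $F_T$, and we identify its ideals with the ideals of $\Oc$ prime to $\tf$. Its dual lattice $\Oc_T^\vee$ is generated by the inverse different. By the product formula,
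\begin{equation}\label{eq:sep}
 \nm x_T\ge1\quad(0\ne x\in\Oc_T),\qquad \nm\gamma_T\ge\Delta^{-1}\quad(0\ne\gamma\in\Oc_T^\vee).
\end{equation}
We normalize the Haar measure on $F_T$ so that $\Oc_T$ has covolume $1$, and use the dual measure for frequencies. Fourier transforms, on $F_T$ as well as on $\Oc_T$, are taken with the kernel $\ee(\theta x)$. For $\alpha\in F/\Oc_T^\vee$, we let $N(\alpha)$ be the norm of the denominator $\{x\in\Oc_T\colon x\alpha\in\Oc_T^\vee\}$. Note that $N(\alpha)>z$ if $\alpha\ne0$.

A \emph{box} is a pair $b,\eta\in F_T^\times$ with $|\eta_v/b_v|_v\le y^{-2}$ for $v\mid\infty$ and $|\eta_v/b_v|_v<1$ for $v\mid\tf$, and such that
\[
 X\le\nm b_T\le Xe^{O(L\log L)},\qquad \nm{b/\eta}_T\le e^{O(L\log L)} .
\]
Let $\Theta$ be the product of $\Theta_\infty$ with the indicator functions of the $\Oc_v$, $v\mid\tf$, and let $V\coloneqq\int\Theta=e^{O(L)}$. Given a box, we put $j\coloneqq\lfloor\log\nm b_T/\log y\rfloor=k+O(L)$ and define
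\[
 \mu(x)\coloneqq\frac1Z\,r_j(x\Oc_T)\,\Theta\Big(\frac{x-b}{\eta}\Big)\quad(x\in\Oc_T),\qquad Z\coloneqq\frac{c_Fc_Tc_\omega V\nm{\eta/b}_T}{\sqrt j}\ge Y^{-o(1)} .
\]
Here $c_T\ge e^{-O(n)}$ is the constant for which our Haar measure on $F_T^\times$ is $c_T\,dx/\nm x_T$.

For $|t|\le y$, set $\Theta_t(s)\coloneqq\Theta(s)\nm{1+\eta s/b}_T^{it-1}$. The local factors of $\Theta_t$ and $\Theta$ agree at the finite places. At each infinite place they differ by $O(1/y)$, and so do their derivatives of bounded order. Since $\wh\Theta\ge0$ and $\Theta(0)=1$, we infer that
\begin{equation}\label{eq:Theta}
\begin{gathered}
 \Theta_t=\big(1+O(n/y)\big)\Theta,\qquad \int\big|\wh\Theta_t(\beta)\big|d\beta\le\big(1+O(1/y)\big)^n\ll1,\\
 \big|\wh\Theta_t(\beta)\big|\le e^{O(L)}\br\beta^{-1},\qquad \int\big|\wh\Theta_t(\beta)\big|\br\beta\,d\beta\le e^{O(L)} .
\end{gathered}
\end{equation}
Uniformity in the degree depends on the absence of a factor $e^{O(n)}$ in the second bound.

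\subsection{The major arcs}

We next evaluate $\wh\mu$ near points with small denominator.

\begin{prop}\label{prop:major}
Let $\alpha\in F/\Oc_T^\vee$ and $\beta\in F_T$ satisfy $N(\alpha)\br{\eta\beta}\le Y^4$. Then
\[
 \wh\mu(\alpha+\beta)=\frac{\ee(\beta b)}{V}\int_{-y}^y\sigma_\alpha(t)\wh\Theta_t(\eta\beta)\,dt+O\Big(Y^{-7/2+o(1)}N(\alpha)^{1/2}\br{\eta\beta}^{1/2}\Big),
\]
where $\sigma_\alpha$ does not depend on $\beta$. Moreover, there is a function $\sigma^*$, independent of $\alpha$, with
\[
 |\sigma_\alpha(t)|\le N(\alpha)^{-3/4}\sigma^*(t),\qquad \int_{-y}^y\sigma^*(t)\,dt\ll1,\qquad \int_{-y}^y\sigma_0(t)\,dt=1+o(1).
\]
\end{prop}

\begin{proof}
Let $\qf$ be the denominator of $\alpha$, so that $\ee(\alpha x)=\prod_{\lf\mid\qf}\ee_\lf(-\alpha x)$ for $x\in\Oc_T$. For $\df\mid\qf^\infty$ and $g\in\A^\times$, define
\[
 \phi_\df(g)\coloneqq\Theta\Big(\frac{g_T-b}{\eta}\Big)\ee(\beta g_T)\prod_{\lf\mid\qf}\ee_\lf(-\alpha g_\lf)
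\]
if $g/\varpi_\df$ is a unit at every prime outside $T$, and $\phi_\df(g)\coloneqq0$ otherwise. Separating the prime factors of $x\Oc_T$ which divide $\qf$ from the others, we obtain
\begin{equation}\label{eq:split}
 Z\,\wh\mu(\alpha+\beta)=\sum_{m=0}^j\binom jm\sum_{\df\mid\qf^\infty}r_m(\df)\sum_{(\af,\tf\qf)=1}r_{j-m}(\af)\sum_{x\in F^\times}\phi_\df\big(x\varpi_\af^{-1}\big).
\end{equation}

Put $Q_v\coloneqq|b_v/\eta_v|_v\max(1,|\eta_v\beta_v|_v)$ for $v\in T$. The function $\phi_\df$ is supported in $b\varpi_\df\Omega$. It is invariant under $K(\mf)$, where $\mf$ is the product of $\qf$ and the powers of norm $Q_v$ of the primes $v\mid\tf$. Each derivation at $v\mid\infty$ costs a factor $O(Q_v)$. Thus Proposition \ref{prop:equi} applies, with
\[
 \Cc=\nm{b/\eta}_T\,N(\alpha)\br{\eta\beta}\le X .
\]
We have $\sum_{\lf\mid\qf}p(\lf)\ll y^{-1}\log X=o(\tau)$. By the binomial theorem, the error terms in \eqref{eq:split} add up to at most $e^{O(L)}\Cc^{1/2}(2\tau)^j$. Since $(2\tau)^j\le Y^{-7/2+o(1)}$, this gives the claimed error.

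For the main terms, we compute
\[
 \wt\phi_\df\big(\nm\cdot^{it}\big)=c_T\nm{\eta/b}_T\nm b_T^{it}\,\ee(\beta b)\,\wh\Theta_t(\eta\beta)\,\N\df^{-it}c(\df),
\]
where $c(\df)$ is the mean of a primitive additive character modulo $\qf'\coloneqq\qf/(\qf,\df)$ over the invertible classes. This normalized Ramanujan sum vanishes unless $\qf'$ is squarefree, in which case it equals $\prod_{\lf\mid\qf'}(1-\N\lf)^{-1}$. As $\N\lf>z$ here, we get $|c(\df)|\le(\N\qf')^{-3/4}\le(\N\df/\N\qf)^{3/4}$. The asserted formula therefore holds with
\[
 \sigma_\alpha(t)\coloneqq\frac{\sqrt j}{c_\omega}\nm b_T^{it}\sum_{m=0}^j\binom jm\rho_{\tf\qf}(t)^{j-m}\sum_{\df\mid\qf^\infty}r_m(\df)\N\df^{-it}c(\df),
\]
and we have
\[
 |\sigma_\alpha(t)|\le\frac{\sqrt j}{c_\omega}\N\qf^{-3/4}\Big(|\rho_{\tf\qf}(t)|+\sum_{\lf\mid\qf}p(\lf)\N\lf^{3/4}\Big)^j .
\]
The last sum is $O(y^{-1/4}\log X)=o(1/k)$, because $y\ge L^9$. By Lemma \ref{lem:primes}, we may take $\sigma^*(t)\coloneqq c_\omega^{-1}\sqrt j\,(|\wh\omega(t)|+1/k)^j$. Lemma \ref{lem:laplace} yields the remaining claims.
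\end{proof}

Put $R\coloneqq Y^{11/8}$, and note that $(R^2)^{5/4}=Y^{7/2-1/16}$. Taking $\beta=0$ in Proposition \ref{prop:major} and using \eqref{eq:Theta} and \eqref{eq:r}, we deduce that
\begin{equation}\label{eq:mu}
 \sum_x\mu(x)=1+o(1),\qquad \sum_x\mu(x)^2\le\frac{Y^{1+o(1)}}{X},\qquad \wh\mu(\alpha)\ll N(\alpha)^{-3/4}\quad\big(N(\alpha)\le R^2\big).
\end{equation}

\subsection{The minor arcs}

The remaining frequencies are handled by a bilinear estimate.

\begin{prop}\label{prop:minor}
If $\theta\in F_T/\Oc_T^\vee$ is not of the form $\alpha+\beta$ with $N(\alpha)\br{\eta\beta}\le Y^4$, then
\[
 |\wh\mu(\theta)|\le Y^{-5/4+o(1)} .
\]
\end{prop}

\begin{proof}
Lift $\theta$ to $F_T$, and put $\Phi(x)\coloneqq\Theta((x-b)/\eta)$. We write $r_j$ as the convolution of $r_m$ and $r_{j-m}$, where $m\coloneqq\lceil\frac{7k}{2\kappa}\rceil$.

\smallskip\noindent\textbf{Step 1: Passing from ideals to elements.}
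Let $\af$ be prime to $\tf$ with $r_m(\af)\ne0$. Then $\N\af=Y^{7/2+o(1)}$. By Minkowski's theorem, we may choose $0\ne d\in\af$ with $|d|_v\le(\sqrt\Delta\,\N\af)^{1/n}$ for all $v\mid\infty$. Thus $d\Oc=\af\cf$ with $\N\cf\le\sqrt\Delta$. We sort the ideals $\af$ according to $\cf$ and the integers $\lfloor\log|d|_v\rfloor$, $v\mid\infty$. There are at most $\zeta_F(2)\Delta\cdot O(\log X)^n=e^{O(L)}$ classes, so it suffices to treat one of them.

Within this class $d$ determines $\af$. Fix one of its elements $d_0$. Then $|d/d_0|_v\asymp1$ for $v\mid\infty$, $|d/d_0|_v=1$ for $v\mid\tf$, and $\nm{d_0}_T=Y^{7/2+o(1)}$. The class contributes to $Z\wh\mu(\theta)$ the amount
\[
 \Sigma\coloneqq\sum_{w\in\cf^{-1}\Oc_T}r_{j-m}(w\cf\Oc_T)\sum_dr_m\big(d\cf^{-1}\big)\Phi(dw)\ee(\theta dw).
\]
Two values of $w$ which occur here and generate the same ideal differ by a unit of $\Oc$ with bounded conjugates. There are $e^{O(n)}$ such units, because distinct elements of $\Oc$ differ by at least $1$ at some infinite place. The Cauchy--Schwarz inequality and \eqref{eq:r} now give
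\begin{equation}\label{eq:CS}
 |\Sigma|^2\le e^{O(n)}\max(r_{j-m})\sum_{d,d'}r_m\big(d\cf^{-1}\big)r_m\big(d'\cf^{-1}\big)|G(d,d')|,
\end{equation}
where $G(d,d')\coloneqq\sum_{w\in\cf^{-1}\Oc_T}\Phi(dw)\Phi(d'w)\ee(\theta(d-d')w)$.

\smallskip\noindent\textbf{Step 2: Poisson summation.}
At an infinite place, the function $w\mapsto\Phi(dw)\Phi(d'w)$ is a smooth bump on the scale $|\eta_v/d_0|_v$. At a finite place, it is zero or the indicator function of a coset of $(\eta_v/d_0)\Oc_v$. Writing $\xi_\gamma\coloneqq\theta(d-d')-\gamma$, we obtain for any fixed $A$ that
\[
 |G(d,d')|\le e^{O(L)}\nm{\eta/d_0}_T\sum_{\gamma\in\Oc_T^\vee}\br{\eta\xi_\gamma/d_0}^{-A}.
\]
We have $\nm{\eta/d_0}_T=XY^{-7/2+o(1)}>2^n\Delta$. By \eqref{eq:sep}, the translates of $\{x\colon|x_v|_v\le1\text{ for all }v\in T\}$ by the points $\eta\xi_\gamma/d_0$ are disjoint. Comparison with an integral then shows that $\sum_\gamma\br{\eta\xi_\gamma/d_0}^{-2}\le e^{O(|T|)}=Y^{o(1)}$. In particular, $|G(d,d)|\le XY^{-7/2+o(1)}$.

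Now let $d\ne d'$, and suppose that $\br{\eta\xi_\gamma/d_0}\le Y^{1/4}$ for some $\gamma$. Then $\theta=\alpha+\beta$ with $\alpha\coloneqq\gamma/(d-d')$ and $\beta\coloneqq\xi_\gamma/(d-d')$. Since $N(\alpha)\le\nm{d-d'}_T$, we get
\[
 N(\alpha)\br{\eta\beta}\le\prod_{v\in T}\max\big(\nm{d-d'}_v,\nm{\eta\xi_\gamma}_v\big)\le e^{O(n)}\nm{d_0}_T\br{\eta\xi_\gamma/d_0}\le Y^{15/4+o(1)},
\]
contrary to our assumption. Choosing $A=4\kappa+6$, we conclude that $|G(d,d')|\le1$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
Inserting these bounds into \eqref{eq:CS} and using \eqref{eq:r}, we find that
\[
 |\Sigma|^2\le Y^{o(1)}\max(r_{j-m})\Big(1+\max(r_m)XY^{-7/2}\Big)\le\frac{Y^{9/2+o(1)}}{X}+Y^{-5/2+o(1)} .
\]
As $X\ge Y^9$, the claim follows.
\end{proof}

\subsection{A restriction estimate}

The following lemma shows that the non-zero fractions are negligible for every function dominated by $\mu$.

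\begin{lemma}\label{lem:restr}
If $f$ is a complex-valued function on $\Oc_T$ with $|f|\le\mu$, then
\[
 \sum_{\substack{\alpha\ne0\\ N(\alpha)\le R}}N(\alpha)^{-3/4}\big|\wh f(\alpha)\big|^2\ll z^{-1/100}.
\]
\end{lemma}

\begin{proof}
Let $P$ be the operator sending $f_0\in\ell^2(\mu)$ to $(N(\alpha)^{-3/8}\wh{f_0\mu}(\alpha))_\alpha$, with $\alpha$ in the above range. Since $f/\mu$ has norm $O(1)$ in $\ell^2(\mu)$, it suffices to bound the norm of $PP^*$. By \eqref{eq:mu} and the inequality $N(\alpha)>z$, its matrix entries satisfy
\[
 N(\alpha)^{-3/8}\,\wh\mu(\alpha-\alpha')\,N(\alpha')^{-3/8}\ll z^{-0.01}N(\alpha)^{-0.37}N(\alpha-\alpha')^{-0.75}N(\alpha')^{-0.37}.
\]
Schur's test with the weight $N(\alpha)^{-1.1}$ reduces the lemma to the estimate
\begin{equation}\label{eq:schur}
 \sum_{\alpha'\in F/\Oc_T^\vee}N(\alpha-\alpha')^{-0.75}N(\alpha')^{-1.47}\ll N(\alpha)^{-0.73}.
\end{equation}

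As $F/\Oc_T^\vee\cong\bigoplus_{\lf\notin T}F_\lf/\Oc_\lf$, the sum in \eqref{eq:schur} is an Euler product. Let $q\coloneqq\N\lf>z$, and let $q^m$ be the norm of the $\lf$-part of the denominator of $\alpha$. If $m=0$, then the factor at $\lf$ is at most $1+2q^{-1.22}$. There are at most $n$ primes of any given norm, so these factors have product at most $\exp(O(nz^{-0.22}))\ll1$. If $m\ge1$, then we distinguish whether the denominator of $\alpha'$ at $\lf$ is smaller than, equal to, or larger than that of $\alpha$. The factor at $\lf$ is then at most
\[
 q^{-0.75m}\sum_{0\le\ell<m}q^{-0.47\ell}+q^{-1.47m}\sum_{0\le\ell\le m}q^{0.25\ell}+\sum_{\ell>m}q^{-1.22\ell}\le6q^{-0.75m}\le q^{-0.73m},
\]
because $z$ is large. This proves \eqref{eq:schur}.
\end{proof}

\section{The unit equation and the proofs of the main results}\label{sec:proofs}

\subsection{Counting solutions}

Let $a\in U_1$ satisfy $\ord_\pf(1-a)=1$ and $\hgt(a)\ll L\log L$. We take $\tf$ to be the product of the distinct primes which equal $\pf$, have norm at most $z$, or occur in the factorization of $a$. Then $\log\N\tf\ll\log y+nz+\hgt(a)\ll L\log L$, and $a\in\Oc_T^\times$. Put $a_v^*\coloneqq a$ if $|a|_v>1$ and $a_v^*\coloneqq1$ otherwise. Define $\lambda,b,\eta,\eta'\in F_T^\times$ by $b\coloneqq\lambda(1-a)$ and
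\[
 (\lambda_v,\eta_v,\eta_v')\coloneqq\begin{cases}\big(X^{1/n},\;y^{-2}b_v,\;y^{-4}b_v/a_v^*\big)&\text{if }v\mid\infty,\\[2pt] \big(1,\;\varpi_vb_v,\;\varpi_vb_v/a_v^*\big)&\text{if }v\mid\tf .\end{cases}
\]
We have $1\le\nm{1-a}_T\le2^ne^{\hgt(a)}$ and $\nm{a^*}_T\le e^{\hgt(a)}$. Moreover, $|(1-a)/a_v^*|_v$ is at most $2$ for $v\mid\infty$ and at most $1$ for $v\mid\tf$. Hence $(\lambda,\eta')$ and $(b,\eta)$ are boxes. We denote their measures by $\mu$ and $\nu$, respectively. For functions $f_1,f_2$ on $\Oc_T$, put
\[
 \Lambda(f_1,f_2)\coloneqq V\nm\eta_T\sum_{u,u'\in\Oc_T}f_1(u)f_2(u')\,\nu(u-au').
\]
The next proposition is the quasirandomness property announced in the introduction.

\begin{prop}\label{prop:count}
Uniformly for $|f_1|,|f_2|\le\mu$, we have
\[
 \Lambda(f_1,f_2)=\sum_uf_1(u)\sum_{u'}f_2(u')+o(1).
\]
\end{prop}

\begin{proof}
By orthogonality,
\[
 \Lambda(f_1,f_2)=V\nm\eta_T\int_{F_T/\Oc_T^\vee}\wh f_1(-\theta)\wh f_2(a\theta)\wh\nu(\theta)\,d\theta .
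\]
Below, $\Theta_t$, $\sigma_\alpha$, and $\sigma^*$ refer to the box $(b,\eta)$. For $N(\alpha)\le R$, let $\Mf_\alpha\coloneqq\{\alpha+\beta\colon\br{\eta\beta}\le R\}$.

We first discard the error terms. Outside the union of the $\Mf_\alpha$, Propositions \ref{prop:major} and \ref{prop:minor} together with \eqref{eq:Theta} show that
\[
 |\wh\nu(\theta)|\le Y^{o(1)}\big(R^{-3/4}+Y^{-3/2}+Y^{-5/4}\big)=Y^{-33/32+o(1)} .
\]
On each $\Mf_\alpha$, the error term of Proposition \ref{prop:major} satisfies the same bound. By Parseval's identity and \eqref{eq:mu}, these terms contribute at most
\[
 V\nm\eta_T\,Y^{-33/32+o(1)}\,\frac{Y^{1+o(1)}}{X}\le Y^{-1/32+o(1)} .
\]

Next, the main terms on the sets $\Mf_\alpha\setminus\Mf_0$ with $\alpha\ne0$ contribute at most
\[
 \nm\eta_T\int_{-y}^y\sigma^*(t)\int_{F_T}\big|\wh\Theta_t(\eta\beta)\big|\sum_{\substack{\alpha\ne0\\N(\alpha)\le R}}N(\alpha)^{-3/4}\big|\wh f_1(-\alpha-\beta)\wh f_2(a\alpha+a\beta)\big|\,d\beta\,dt .
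\]
Multiplication by $a$ permutes the $\alpha$ and preserves $N(\alpha)$. We apply the Cauchy--Schwarz inequality, and then Lemma \ref{lem:restr} to $f_1(x)\ee(-\beta x)$ and $f_2(x)\ee(a\beta x)$. The sum over $\alpha$ is thus $O(z^{-1/100})$ for every $\beta$. By \eqref{eq:Theta}, so is the whole expression.

It remains to consider the main term on $\Mf_0$. The set $\{\beta\colon\br{\eta\beta}\le R\}$ injects into $F_T/\Oc_T^\vee$ by \eqref{eq:sep}, since $2^nR^2<\nm\eta_T/\Delta$. By \eqref{eq:Theta}, extending the integral to all $\beta\in F_T$ introduces an error $O(e^{O(L)}/R)$. Fourier inversion turns the extended integral into
\[
 \sum_{u,u'}f_1(u)f_2(u')\int_{-y}^y\sigma_0(t)\,\Theta_t\Big(\frac{u-au'-b}{\eta}\Big)dt .
\]
Here $u=\lambda+\eta's$ and $u'=\lambda+\eta's'$ with $|s_v|_v,|s_v'|_v\le1$. Hence the argument of $\Theta_t$ equals $(\eta'/\eta)(s-as')$. It has absolute value at most $2y^{-2}$ at $v\mid\infty$ and lies in $\Oc_v$ at $v\mid\tf$. Therefore $\Theta_t$ takes the value $1+O(n/y)$ there, and the integral over $t$ is $1+o(1)$.
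\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:unit} and of Corollary \ref{cor:main}}

We start with the statement on the unit equation.

\begin{proof}[Proof of Theorem \ref{thm:unit}]
The element $\pi$ is provided by Proposition \ref{prop:gens} (1). Let $H\subseteq U_1$ be the subgroup generated by the $x\in U_S$ with $1-x\in\pi U_S$. By Proposition \ref{prop:gens} (2), it suffices to show that $\chi(a)=1$ for every $a$ as in the previous subsection and every unitary character $\chi$ of $U_S$ that is trivial on $H$.

All primes dividing $\tf$, except for $\pf$, lie in $S$. An element of the support of $\mu$ is a unit at every $v\mid\tf$, and an element of the support of $\nu$ has the same valuation as $1-a$ at every $v\mid\tf$. Consequently, $\mu$ is supported on $U_S$ and $\nu$ is supported on $\pi U_S$. If $\mu(u)\mu(u')\nu(u-au')\ne0$, then $x\coloneqq au'/u$ satisfies $1-x\in\pi U_S$, so that $\chi(x)=1$. This shows that
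\[
 \Lambda(\overline\chi\mu,\chi\mu)=\overline{\chi(a)}\,\Lambda(\mu,\mu).
\]
Applying Proposition \ref{prop:count} to both sides and using \eqref{eq:mu}, we obtain
\[
 \Big|\sum_u\chi(u)\mu(u)\Big|^2=\overline{\chi(a)}+o(1),
\]
uniformly in $\chi$. Hence $\re(\chi(a))>-\frac12$ if $L$ is large. The same applies to all powers of $\chi$. Every non-trivial subgroup of the unit circle contains an element of real part at most $-\frac12$, and so $\chi(a)=1$.
\end{proof}

The deduction of Theorem \ref{thm:main} is due to Bass and Tate \cite{BT}, and we recall it for completeness.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\pf$, $S$, and $\pi$ be as in Theorem \ref{thm:unit}, and put $S'\coloneqq S\cup\{\pf\}$. We have $U_{S'}=U_S\times\pi^{\mathbb Z}$, $\{\pi,u\}=\{u,\pi\}^{-1}$, and $\{\pi,\pi\}=\{-1,\pi\}$. Thus the homomorphism
\[
 U_S\longrightarrow\{U_{S'},U_{S'}\}/\{U_S,U_S\},\qquad u\longmapsto\{u,\pi\},
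\]
is surjective. If $1-x=\pi w$ with $x,w\in U_S$, then $\{x,\pi\}=\{x,w\}^{-1}$. By Theorem \ref{thm:unit}, the homomorphism is therefore trivial on the kernel of reduction modulo $\pf$. Since $\partial_\pf\{u,\pi\}$ is the class of $u$ modulo $\pf$, the kernel of $\partial_\pf$ on $\{U_{S'},U_{S'}\}$ equals $\{U_S,U_S\}$.

List the primes outside $S(B)$ as $\pf_1,\pf_2,\dots$ in order of non-decreasing norm, and put $S_m\coloneqq S(B)\cup\{\pf_1,\dots,\pf_m\}$. Given $\xi\in K_2(\Oc_{S(B)})$, choose $m\ge0$ minimal with $\xi\in\{U_{S_m},U_{S_m}\}$. If $m\ge1$, then $\partial_{\pf_m}(\xi)=1$ by \eqref{eq:loc}, and the previous paragraph contradicts minimality. Hence $m=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) Take $B=C(n^6+\log\Delta)^\kappa$. The group $U_S$ can be generated by $n+|S|\ll nB\ll(\log\Delta)^{6\kappa+1}$ elements. By Theorem \ref{thm:main}, the abelian group $K_2(\Oc_S)$ can be generated by $O((\log\Delta)^{12\kappa+2})$ elements, and so can its subgroup $K_2(\Oc)$.

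(2) The map $\St_N(\Oc_S)\to\SL_N(\Oc_S)$ is surjective for $N\ge3$ by \cite{BMS}. As $\Oc_S$ has dimension $1$, its kernel injects into $K_2(\Oc_S)$ for $N\ge4$ by \cite{vdK}. The elements $h_{12}(uu')h_{12}(u)^{-1}h_{12}(u')^{-1}$ lie in this kernel and map to the symbols of $S$-units \cite[\S9]{Mil}. By Theorem \ref{thm:main}, they generate the kernel.
\end{proof}

\end{document}
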